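# Optimal fidelity tomography with limited entanglement and limited adaptivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that at most $t$ copies of a quantum state can be measured jointly. We show that learning a rank-$r$ state on $\mathbb C^d$ to infidelity $\varepsilon$ takes
$$\Theta\!\left(\frac{dr}{\varepsilon}\Big(1+\frac{r}{\sqrt{1+\varepsilon t}}\Big)\right)$$
copies, for all $d$, $r$ and $t$. For single-copy measurements and no rank promise, we also determine the cost of using only $k$ adaptive rounds. When $d\ge200k$, it is $d^3\varepsilon^{-2^k/(2^k-1)}$ up to a factor polynomial in $k$. The algorithms are a quantum form of adaptive importance sampling.

## 1. Introduction

A *$t$-copy protocol* receives copies of an unknown state $\rho$ on $\mathbb C^d$ of rank at most $r$. It repeatedly applies a POVM to at most $t$ fresh copies, and it keeps only classical information between measurements. Measurements and block sizes may depend on earlier outcomes and on internal randomness. The protocol has *$k$ rounds* if its measurements form $k$ batches, each chosen before any outcome in that batch is seen.

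Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1^2$. The protocol must output a state $\hat\rho$ with $1-F(\rho,\hat\rho)\le\varepsilon$ with probability at least $2/3$, for every such $\rho$. Let $N(d,r,t,\varepsilon)$ be the least worst-case number of copies needed.

### Best previous results

* **Unrestricted measurements.** The complexity is $\Theta(dr/\varepsilon)$. The lower bound is due to Yuen [Y]. The upper bound is due to Pelecanos, Spilecki and Wright [PSW], who removed a logarithm from Haah et al. [H+]. See also [PSTW1].
* **Single copies.** Chen, Huang, Li, Liu and Sellke [CHLLS] and Flammia and O'Donnell [FO] use $dr^2/\varepsilon$ copies times polylogarithmic factors, in logarithmically many rounds. Without adaptivity, the dependence on $1/\varepsilon$ is essentially quadratic [H+].
* **General $t$, in trace norm.** For trace-norm error $\eta$, Nayak and Zhou [NZ] proved that the complexity is $\Theta(dr\eta^{-2}\max\{1,r/\sqrt t\})$, for all $d\ge2$, all $r,t$ and small $\eta$. This completed work of Chen, Li and Liu [CLL] and [PSW]. Keskin et al. [KLMR] independently proved the lower bound for $r=d$.

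Since $\|\rho-\hat\rho\|_1\le2\sqrt{1-F}$, the last result gives
$$N(d,r,t,\varepsilon)\ \ge\ c\,\frac{dr}{\varepsilon}\max\{1,r/\sqrt t\}.\tag{1}$$
These results leave a logarithmic gap at $t=1$ and a gap as large as $r$ for intermediate $t$.

### New results

Throughout, $c$, $C$ and $\varepsilon_0$ are positive universal constants. The values of $c$ and $C$ may change from line to line.

**Theorem 1.** For $d\ge2$, $1\le r\le d$, $t\ge1$ and $0<\varepsilon\le\varepsilon_0$,
$$N(d,r,t,\varepsilon)=\Theta\Big(\frac{dr}{\varepsilon}\,\kappa\Big),\qquad \kappa:=1+\frac r{\sqrt{1+\varepsilon t}}.$$
The upper bound is attained in $O(\log\log(1/\varepsilon))$ rounds.

In particular, the single-copy complexity is $\Theta(dr^2/\varepsilon)$, and (1) is not tight in general. Joint measurements on up to $1/\varepsilon$ copies save only a constant factor. For large $r$, the unrestricted rate requires $t=\Omega(r^2/\varepsilon)$, whereas $t=r^2$ suffices in trace norm. When $r=d$, this means measuring a constant fraction of all the copies at once.

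**Theorem 2.** Let $N_k(d,\varepsilon)$ be the complexity for $r=d$, $t=1$ and $k$ rounds. Put $e(k)=2^k/(2^k-1)$. For $k\ge1$, $d\ge200k$ and $0<\varepsilon\le\varepsilon_0$,
$$c\,k^{-5}\,d^3\varepsilon^{-e(k)}\ \le\ N_k(d,\varepsilon)\ \le\ C\,k^3\,d^3\varepsilon^{-e(k)}.$$

For example, two rounds cost $\Theta(d^3\varepsilon^{-4/3})$ in large dimension, although they achieve $O(1/\varepsilon)$ for a qubit [FO]. A protocol with $O(d^3/\varepsilon)$ copies and $k\le d/200$ rounds must satisfy $2^k\log(Ck^5)\ge\log(1/\varepsilon)$. So for $d\ge\log\log(1/\varepsilon)$, reaching the optimal single-copy rate takes $\Theta(\log\log(1/\varepsilon))$ rounds.

### Method and credits

The guiding idea comes from Delyon and Portier's analysis of adaptive importance sampling [DP]. Samples reweighted by the policy that generated them are conditionally unbiased, however that policy was chosen. They can therefore be used to learn the policy itself, at no asymptotic cost relative to an oracle that knows it.

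Here the policy is a filter $K$ applied to each copy, and reweighting is the map $X\mapsto K^{-1}XK^{-1}$. The target policy is $K\propto(\rho+\tau I)^{-1/2}$. We prove a nonasymptotic oracle property: learning this filter costs only a constant times one use of it.

Our base measurement is a version of the Gaussian measurement of [NZ]. Its second moments parallel those in [PSW, PSTW1], and relative-error bounds for unrestricted measurements appear in [PSTW2]. Suppressing large eigenvalues by projection is the method of [CHLLS, FO]. Recursive preconditioning is known in covariance estimation [KLSU]. Exponents like $e(k)$ occur in batched bandits [PRCS] and in Gaussian-state tomography [CGYZ].

The lower bound of Theorem 1 applies a Fisher information bound of [NZ] to a diluted family of states. The lower bound of Theorem 2 uses a Hardy inequality to pass from one round to the next.

## 2. Preliminaries

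### Bures distance

For $Y,Z\succeq0$, let $d_B(Y,Z)$ be the minimum of $\|R-S\|_F$ over square matrices with $RR^*=Y$ and $SS^*=Z$. This is a metric, and
$$d_B(Y,Z)^2=\operatorname{tr}Y+\operatorname{tr}Z-2\|\sqrt Y\sqrt Z\|_1 .$$
For $A\succ0$ with eigenvalues $a_i$, define, in an eigenbasis of $A$,
$$\|X\|_A^2=\sum_{i,j}\frac{|X_{ij}|^2}{a_i+a_j}.$$
We use three facts.

* **(B1)** For a projector $P$, we have $d_B(PYP,PZP)\le d_B(Y,Z)$ and $d_B(Y,PYP)^2\le\operatorname{tr}((I-P)Y)$.
* **(B2)** For states, $d_B^2\le2(1-F)$. For a state $\rho$ and a nonzero $\sigma\succeq0$, we have $1-F(\rho,\sigma/\operatorname{tr}\sigma)\le d_B(\rho,\sigma)^2$.
* **(B3)** If $Y,Z\succeq\alpha A\succ0$, then $d_B(Y,Z)^2\le\alpha^{-1}\|Y-Z\|_A^2$.

The first two follow directly from the two formulas for $d_B$. For (B3), let $(y_i,u_i)$ and $(z_j,v_j)$ be the eigenpairs of $Y$ and $Z$. Then
$$\|\sqrt Y-\sqrt Z\|_F^2=\sum_{i,j}\frac{|u_i^*(Y-Z)v_j|^2}{(\sqrt{y_i}+\sqrt{z_j})^2}\le\langle Y-Z,\Phi^{-1}(Y-Z)\rangle,$$
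where $\Phi(X)=YX+XZ$. The positive operator $\Phi$ dominates $X\mapsto\alpha(AX+XA)$, and inversion reverses this order.

### Schur–Weyl duality

For a partition $\lambda$ of $m$, let $\Pi_\lambda$ be the isotypic projector on $(\mathbb C^d)^{\otimes m}$. Let $\ell(\lambda)$ be the number of rows of $\lambda$. The projector $\Pi_\lambda$ commutes with permutations and with every $X^{\otimes m}$. We use the following standard facts.

**(S1)** If $G$ is a $d\times\ell$ standard complex Gaussian matrix, Wick's formula and the content formula give
$$\mathbb E(GG^*)^{\otimes m}=\sum_{\pi\in S_m}\ell^{\,\mathrm{cycles}(\pi)}\pi=\sum_\lambda c_\lambda(\ell)\Pi_\lambda,\qquad c_\lambda(\ell)=\prod_{(i,j)\in\lambda}(\ell+j-i).$$

**(S2)** For a unit vector $z$, the operator $\sum_{i=1}^m(zz^*)^{(i)}$ is at most $\lambda_1$ on the range of $\Pi_\lambda$. Here the superscript indicates the tensor factor. For a partition $\mu$ of $m-1$, the projectors $\Pi_\lambda$ and $\Pi_\mu\otimes I$ commute. Their product vanishes unless $\lambda$ is $\mu$ with one box added.

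**(S3)** Measuring $\{\Pi_\lambda\}$ on $\sigma^{\otimes m}$ gives $\ell(\lambda)\le\min\{m,\operatorname{rank}\sigma\}$ and $\mathbb E\ell(\lambda)\le C\sqrt m$. If $\sigma$ is maximally mixed on $s$ dimensions, then $\mathbb E\lambda_1\le C(\sqrt m+m/s)$.

To see (S3), recall that $\lambda$ is distributed as the RSK shape of an i.i.d. word drawn from the spectrum of $\sigma$ (see [OW]). Thus $\ell(\lambda)$ and $\lambda_1$ are the lengths of the longest strictly decreasing and weakly increasing subsequences. Union bounds give
$$\Pr[\ell(\lambda)\ge j]\le\binom mj\frac1{j!},\qquad \Pr[\lambda_1\ge j]\le\binom mj\binom{s+j-1}{j}s^{-j}.$$
These are at most $2^{-j}$ for $j\ge C\sqrt m$ and for $j\ge C(\sqrt m+m/s)$, respectively.

## 3. An importance-sampling estimator

Fix $0\preceq K\preceq I$, and put $B=K\rho K$ and $p=\operatorname{tr}B$. Split $n$ copies into blocks of size $t$ and at most one smaller block. Treat each block as follows.

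1. Apply the instrument with Kraus operators $K$ and $(I-K^2)^{1/2}$ to every copy. Keep the $m$ copies that give the first outcome.
2. On those copies, measure the POVM with outcomes $(\lambda,G)$ and elements
$$c_\lambda(\ell)^{-1}\,\Pi_\lambda\,(GG^*)^{\otimes m}\,\gamma_\ell(dG),\qquad \ell=\ell(\lambda).$$
Here $\gamma_\ell$ is the standard Gaussian measure on $\mathbb C^{d\times\ell}$. If $m=0$, set $\ell=0$ and $GG^*=0$.

Step 2 is a POVM by (S1), since $c_\lambda(\ell(\lambda))>0$. The two steps together form one POVM on the block. Summing over blocks, set
$$W=\sum GG^*,\qquad L=\sum\ell,\qquad \hat B=\frac{W-LI}{n}.$$
By (S3) and Jensen's inequality,
$$\mathbb EL\le Cn\,g(p)+r,\qquad g(p):=\min\{p,\ \sqrt{p/t},\ r/t\}.\tag{2}$$
If $K$ is chosen from earlier data, all statements in this section hold conditionally on those data.

**Lemma 3.** For every Hermitian $H\prec I$, with $M=(I-H)^{-1}$,
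$$\mathbb E\big[e^{\operatorname{tr}HW}\det(I-H)^L\big]=\big(1+\operatorname{tr}B(M-I)\big)^n .$$

*Proof.* The measure $e^{\operatorname{tr}HGG^*}\det(I-H)^\ell\gamma_\ell(dG)$ is the law of $M^{1/2}G$ for $G\sim\gamma_\ell$. Integrate the weight $e^{\operatorname{tr}HGG^*}\det(I-H)^\ell$ against the POVM of step 2. By (S1), the result is
$$\sum_\lambda (M^{1/2})^{\otimes m}\Pi_\lambda(M^{1/2})^{\otimes m}=M^{\otimes m}.$$
A block of size $t'$ therefore contributes the factor
$$\sum_m\binom{t'}m(1-p)^{t'-m}(\operatorname{tr}BM)^m=(1-p+\operatorname{tr}BM)^{t'}.$$
Multiply over the independent blocks. ∎

**Lemma 4.**

(a) We have $\mathbb E\hat B=B$. In any fixed orthonormal basis,
$$\mathbb E|\hat B_{ij}-B_{ij}|^2\le\frac{B_{ii}+B_{jj}+Cg(p)+r/n}{n}.$$

(b) Let $\eta>0$ and $0<\delta<1$. If $n\ge C\delta^{-2}d\,(\eta+g(p))/\eta^2$, then with probability at least $1-3\delta$,
$$\pm(\hat B-B)\preceq\tfrac18(B+\eta I).$$

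*Proof.* (a) Apply Lemma 3 to $\theta H$ and expand to second order at $\theta=0$. This is legitimate because $L\le n$ and $W$ has exponential moments. We get $\mathbb E\operatorname{tr}H\hat B=\operatorname{tr}HB$ and
$$n^2\operatorname{Var}(\operatorname{tr}H\hat B)=\mathbb EL\,\operatorname{tr}H^2+2n\operatorname{tr}BH^2-n(\operatorname{tr}BH)^2 .$$
Apply this to the real and imaginary parts of an entry, and use (2).

(b) Take $H=\theta uu^*$ with $\|u\|=1$ and $|\theta|\le1/2$, and put $b=u^*Bu$. We have $\log(1-\theta)\ge-\theta-\theta^2$ and $\theta/(1-\theta)\le\theta+2\theta^2$. So Lemma 3 gives
$$\mathbb E\exp\big(\theta n\,u^*(\hat B-B)u-\theta^2(L+2nb)\big)\le1 .$$
Set
$$\Lambda=\frac{\mathbb EL}{n\delta},\qquad \theta=\frac{\eta}{32(\eta+\Lambda)},\qquad y=\frac{5d}\delta .$$
Markov's inequality for $\pm\theta$ shows that, except with probability $2e^{-y}$,
$$|u^*(\hat B-B)u|\le\theta(L/n+2b)+\frac y{\theta n}.\tag{3}$$

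The hypothesis gives $r/n\le\eta$, so (2) gives $\Lambda\le C(g(p)+\eta)/\delta$. With a large enough constant in the hypothesis, it follows that $y/(\theta n)\le\eta/32$. The event $L/n\le\Lambda$ has probability at least $1-\delta$. On that event, the right side of (3) is at most $(b+\eta)/16$.

Let $Z=(B+\eta I)^{-1/2}(\hat B-B)(B+\eta I)^{-1/2}$. Take a $\frac14$-net of the unit sphere with at most $9^{2d}$ points. For each net point $z$, apply (3) with $u\propto(B+\eta I)^{-1/2}z$. Since $9^{2d}e^{-y}\le\delta$, with probability at least $1-3\delta$ we have $|z^*Zz|\le1/16$ on the whole net. Hence $\|Z\|\le1/8$. ∎

## 4. Learning the filter

Call $A$ a *$\tau$-envelope* if
$$\tfrac12(\rho+\tau I)\preceq A\preceq\tfrac32(\rho+\tau I).$$
Call $K$ a *$\tau$-filter* if
$$0\prec K\preceq I,\qquad \operatorname{tr}K\rho K\le r\tau,\qquad K^{-2}\preceq3(I+\rho/\tau).$$

The identity is a $(1/r)$-filter. If $A$ is a $\tau$-envelope, then $K=(\tau A^{-1}/2)^{1/2}$ is a $\tau$-filter. The first and third conditions are immediate, and the second holds because
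$$\operatorname{tr}K\rho K\le\tau\operatorname{tr}\big(\rho(\rho+\tau I)^{-1}\big)\le r\tau .$$
If a construction below is undefined because an earlier step failed, the protocol outputs an arbitrary state.

**Lemma 5 (policy update).** Let $\varepsilon/r\le\tau'\le\tau$. Given a $\tau$-filter, one round with $\lceil C\delta^{-2}d\kappa\tau/\tau'^2\rceil$ copies produces a $\tau'$-envelope with probability at least $1-3\delta$.

*Proof.* Since $p\le r\tau$ and $\tau\ge\varepsilon/r$,
$$g(p)\le r\tau\min\{1,(\varepsilon t)^{-1/2}\}\le2\kappa\tau .$$
So Lemma 4(b) applies with $\eta=\tau'$. The reweighted estimator $\tilde\rho=K^{-1}\hat BK^{-1}$ then satisfies
$$\pm(\tilde\rho-\rho)\preceq\tfrac18(\rho+\tau'K^{-2})\preceq\tfrac18(4\rho+3\tau'I)\preceq\tfrac12(\rho+\tau'I).$$
Output $\tilde\rho+\tau'I$. ∎

An oracle holding an $(\varepsilon/r)$-filter would use $O(dr\kappa/\varepsilon)$ copies in this lemma. Starting from the identity costs only a constant factor more.

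**Proposition 6.** With $O(dr\kappa/\varepsilon)$ copies and $O(\log\log(1/\varepsilon))$ rounds, one obtains an $(\varepsilon/r)$-envelope with probability at least $0.94$.

*Proof.* Let $\xi_j=2^{(3/2)^j-1}$, and let $J$ be least with $\xi_J\ge1/\varepsilon$. Then $J=O(\log\log(1/\varepsilon))$. Put $\tau_J=1/r$ and $\tau_j=\xi_j\varepsilon/r$ for $j<J$, so that $\tau_0=\varepsilon/r$.

Start with $K=I$. For $j=J-1,\dots,0$, pass from $\tau_{j+1}$ to $\tau_j$ using Lemma 5 with $\delta=2^{-j}/100$. The total failure probability is at most $0.06$. Since $\xi_{j+1}/\xi_j^2=2^{1-(3/2)^j/2}$, the number of copies is at most
$$J+C\,\frac{dr\kappa}\varepsilon\sum_{j\ge0}4^j\,2^{-(3/2)^j/2}=O\Big(\frac{dr\kappa}{\varepsilon}\Big).\qquad∎$$

## 5. The last round and the upper bounds

Fix a $\tau$-envelope $A$ with eigenvalues $a_1\ge\dots\ge a_d\ge\tau/2$, and work in its eigenbasis $e_1,\dots,e_d$. Let $P$ project onto the span of $e_1,\dots,e_r$, and put $Q=I-P$.

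Since $\rho\preceq2A$, we have $\rho_{ii}\le2a_i$. Since $\rho$ has rank at most $r$, we have $a_i\le3\tau/2$ for $i>r$. Thus $Q\rho Q$ has norm at most $3\tau$ and rank at most $r$, which gives
$$\operatorname{tr}Q\rho\le3r\tau .\tag{4}$$

**Lemma 7.** One further round produces a Hermitian $X=PXP$ as follows.

(a) With $n$ single-copy measurements, $\mathbb E\|X-P\rho P\|_A^2\le2r^3/n$.

(b) If $\tau=\varepsilon/r$ and $n\ge r^2/\varepsilon$, then a $t$-copy protocol with $O(n)$ copies achieves $\mathbb E\|X-P\rho P\|_A^2\le Cr^2\kappa/n$.

*Proof.* (a) Use the POVM consisting of $Q$, the elements $e_ie_i^*/r$ for $i\le r$, and the elements
$$\frac1{4r}(e_i+\omega e_j)(e_i+\omega e_j)^*,\qquad i<j\le r,\quad\omega^4=1 .$$
To estimate $\rho_{ii}$, record $r$ on outcome $i$ and $0$ otherwise. To estimate $\rho_{ij}$, record $r\bar\omega$ on an outcome $(i,j,\omega)$ and $0$ otherwise. These estimates are unbiased, with second moments at most $r(\rho_{ii}+\rho_{jj})\le2r(a_i+a_j)$. Average over the $n$ copies and sum over the $r^2$ entries.

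(b) If $\varepsilon t\le1$, then $\kappa\ge r/\sqrt2$ and (a) suffices. So assume $\varepsilon t>1$.

Let $\alpha_h=16^h\tau/2$, and let $J\ge0$ be least with $\alpha_J\ge r/t$. Then $J=O(\log 2r)$. For $h<J$, let $K_h$ project onto the span of those $e_i$ with $i\le r$ and $a_i<\alpha_{h+1}$, and put $n_h=\lceil2^{-h}n\rceil$. Put $K_J=P$ and $n_J=n$. For each $h\le J$, run the estimator of Section 3 with $K=K_h$ on $n_h$ copies. This uses $O(n)$ copies in one round.

For $i,j\le r$, let $a=\max\{a_i,a_j\}$, and let $h\le J$ be largest with $\alpha_h\le a$. Both $e_i$ and $e_j$ lie in the range of $K_h$. Take $X_{ij}$ from run $h$. Note that $r/n_h\le2^h\tau\le2a$.

If $h=J$, then $g(p)\le r/t\le a$. Lemma 4(a) gives $\mathbb E|X_{ij}-\rho_{ij}|^2\le Ca/n$.

If $h<J$, put $\beta=\sqrt{r/(t\alpha_h)}$. Then
$$1<\beta=4^{-h}\frac{\sqrt2\,r}{\sqrt{\varepsilon t}}\le2\cdot4^{-h}\kappa .$$
Here $p\le2r\alpha_{h+1}=32r\alpha_h$, so $g(p)\le\sqrt{p/t}\le Ca\beta$. Lemma 4(a) gives
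$$\mathbb E|X_{ij}-\rho_{ij}|^2\le Ca\beta/n_h\le Ca\kappa/n .$$

In both cases, divide by $a_i+a_j$ and sum over the entries. ∎

**Lemma 8.** From $A$, $\tau$ and $X$ one can compute $\sigma\succeq0$ such that, for every $0<u\le\tau$,
$$d_B(\rho,\sigma)\le\sqrt{\operatorname{tr}Q\rho}+2\sqrt{ru}+\sqrt{\frac{3\tau}{2u}}\;\|X-P\rho P\|_A .$$

*Proof.* The closed convex set
$$\mathcal C=\{Y=PYP\succeq0:\ Y+\tau P\succeq\tfrac23PAP\}$$
contains $P\rho P$. Let $\sigma$ be the projection of $X$ onto $\mathcal C$ in the Hilbert norm $\|\cdot\|_A$. Then $\|\sigma-P\rho P\|_A\le\|X-P\rho P\|_A$.

Every $Y\in\mathcal C$ satisfies
$$Y+uP\succeq\frac u\tau(Y+\tau P)\succeq\frac{2u}{3\tau}PAP,\qquad d_B(Y,Y+uP)^2\le\|\sqrt{Y+uP}-\sqrt Y\|_F^2\le ru .$$
Apply the triangle inequality along the chain
$$\rho,\quad P\rho P,\quad P\rho P+uP,\quad \sigma+uP,\quad \sigma .$$
Use (B1) for the first step, and (B3) on the range of $P$ for the third. ∎

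### Upper bound in Theorem 1

Run Proposition 6. Then run Lemma 7(b) with $n=\lceil r^2\kappa/\varepsilon\rceil$. By Markov's inequality, $\|X-P\rho P\|_A^2\le C\varepsilon$ with conditional probability at least $0.9$.

Apply Lemma 8 with $u=\tau=\varepsilon/r$. Together with (4), it gives $d_B(\rho,\sigma)^2\le C\varepsilon$. By (B2), $\sigma/\operatorname{tr}\sigma$ has infidelity at most $C\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/C$ changes the number of copies by a constant factor. ∎

### Upper bound in Theorem 2

For $k=1$, Lemma 4(a) with $K=I$ and $n\ge d$ gives $\mathbb E\|\hat B-\rho\|_1^2\le Cd^3/n$. Output a state nearest to $\hat B$ in trace norm, and use $1-F(\rho,\hat\rho)\le\|\rho-\hat\rho\|_1$.

For $k\ge2$, put $\zeta=\varepsilon^{e(k)}$ and $\tau_j=\zeta^{1-2^{-j}}/d$. Then
$$\tau_0=1/d,\qquad \tau_k=\varepsilon/d,\qquad \tau_{j-1}/\tau_j^2=d/\zeta .$$
Apply Lemma 5 for $j=1,\dots,k-1$ with $\delta=1/(30k)$. Since $\kappa\le2d$, this uses $O(k^3d^3/\zeta)$ copies. It yields a $\tau_{k-1}$-envelope with probability at least $0.9$.

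In round $k$, use Lemma 7(a) with $n=\lceil d^3/\zeta\rceil$. With probability at least $0.9$, we get $\|X-\rho\|_A^2\le20\zeta$. Here $Q=0$, so Lemma 8 with $u=\tau_k$ gives
$$d_B(\rho,\sigma)^2\le C\Big(d\tau_k+\zeta\frac{\tau_{k-1}}{\tau_k}\Big)=2C\varepsilon .$$
Normalize and rescale $\varepsilon$ as before. ∎

## 6. Lower bounds

### Fisher information on the Grassmannian

From now on, $P$ is a Haar-random rank-$s$ projector on $\mathbb C^D$, and $Q=I-P$. Give the manifold of these projectors the metric induced by the Frobenius norm. Its tangent vectors are the Hermitian matrices $S=PSQ+QSP$.

Choose a basis in which $P$ projects onto the first $s$ coordinates, and let $E_{ab}$ be the matrix units. An orthonormal tangent basis is
$$(\omega E_{ba}+\bar\omega E_{ab})/\sqrt2,\qquad a\le s<b,\quad\omega\in\{1,\mathrm i\}.\tag{5}$$
The geodesic in this direction conjugates $P$ by $\exp(\theta(\omega E_{ba}-\bar\omega E_{ab})/\sqrt2)$. Its second derivative at $\theta=0$ is $E_{bb}-E_{aa}$. Hence, for Hermitian $Y$ and $f_Y(P)=\operatorname{tr}YP$,
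$$\|\nabla f_Y\|_F^2=2\|QYP\|_F^2,\qquad\Delta f_Y=2(s\operatorname{tr}Y-Df_Y).\tag{6}$$

For an observation $x$ with likelihood $q(x\mid P)$, the *score* is $S=\nabla\log q$. The *information* is $\mathcal I=\mathbb E\|S\|_F^2$. Where $q=0$ we also have $\nabla q=0$, and we set $S=0$.

We use two standard properties. Refining an observation cannot decrease its information. The information of an adaptive transcript is the expected sum of the informations of its measurements, because the conditional scores are martingale differences.

We write sums over outcomes. For continuous outcomes these are integrals, and the proofs are unchanged. Indeed, the density of an $n$-copy transcript with respect to its law under $I/d$ is a polynomial in $\rho$ of degree at most $n$, bounded by $d^n$ on states.

If $Y$ is a rank-$s$ projector nearest to $R\succeq0$ in $d_B$, then
$$s-\operatorname{tr}YP\le d_B(Y,P)^2\le4\,d_B(R,P)^2 .\tag{7}$$
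The first inequality is $1-\cos^2\phi\le2(1-\cos\phi)$, summed over the principal angles. The second is the triangle inequality.

**Lemma 9 (a van Trees inequality).** Let $s\le D/4$. If a rank-$s$ projector $Y=Y(x)$ satisfies $\mathbb E\operatorname{tr}YP\ge s/2$, then $\mathcal I\ge D^2s/8$.

*Proof.* Integrate by parts in $P$ for each $x$. By (6) and Cauchy–Schwarz,
$$\frac{Ds}2\le2(D\,\mathbb Ef_Y-s^2)=-\mathbb E\Delta f_Y=\mathbb E\langle\nabla f_Y,S\rangle\le\sqrt{2s\,\mathcal I}.\qquad∎$$

### Limited entanglement

The next bound is due to Nayak and Zhou [NZ]. We include a short proof.

**Lemma 10.** At every $P$, every POVM on $(P/s)^{\otimes m}$ has information at most $C(D/s)\,m(\sqrt m+m/s)$.

*Proof.* All these states commute with every $\Pi_\lambda$. After pinching and refining the POVM, we may assume that each element is $vv^*$ with $v$ in the range of some $\Pi_\lambda$.

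Let $\Gamma_{ba}=\sum_iE_{ba}^{(i)}$, and let
$$\Omega=\sum_{i=1}^mP^{\otimes(i-1)}\otimes Q\otimes P^{\otimes(m-i)} .$$
Put $v_0=P^{\otimes m}v$ and $v_1=\Omega v$. The outcome has probability $q=s^{-m}\|v_0\|^2$. Differentiating along (5) gives
$$\|\nabla q\|_F^2=2s^{-2m}\sum_{a\le s<b}|v_1^*\Gamma_{ba}v_0|^2 .$$

For $a,a'\le s<b,b'$, both $\Gamma_{a'b'}$ and $\Gamma_{bb'}$ annihilate $v_0$. The commutation relations therefore give
$$\langle\Gamma_{b'a'}v_0,\Gamma_{ba}v_0\rangle=\delta_{bb'}\,v_0^*\Gamma_{a'a}v_0 .$$
Since $v_0$ is in the range of $\Pi_\lambda$, (S2) shows that this Gram matrix has norm at most $\lambda_1\|v_0\|^2$. Hence $\|\nabla q\|_F^2/q\le2s^{-m}\lambda_1\|v_1\|^2$.

Summing over outcomes bounds the information by
$$2s^{-m}\sum_\lambda\lambda_1\operatorname{tr}(\Pi_\lambda\Omega)=\frac{2m(D-s)}s\,\mathbb E\lambda_1,$$
where $\lambda$ is measured on $(P/s)^{\otimes(m-1)}\otimes Q/(D-s)$. By (S2), $\lambda_1\le\mu_1+1$, where $\mu$ is measured on the first $m-1$ factors. Now apply (S3). ∎

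**Proof of the lower bound in Theorem 1.** If $r<8$ or $1+\varepsilon t>r^2$, then $\kappa\le9$ and (1) suffices.

Otherwise put $D=d-1$, $s=\lfloor r/8\rfloor\le D/4$ and $w=200\varepsilon\le1$. On $\mathbb C\oplus\mathbb C^D$, consider
$$\rho_P=(1-w)\ \oplus\ wP/s .$$
This state has rank at most $s+1\le r$.

*Information required.* Let $R$ be $s/w$ times the compression of $\hat\rho$ to $\mathbb C^D$. On success, (B1) and (B2) give $d_B(R,P)^2\le2\varepsilon s/w=s/100$. By (7), a nearest projector $Y$ satisfies $\mathbb E\operatorname{tr}YP\ge\frac23\cdot0.96s>s/2$. Lemma 9 gives $\mathcal I\ge D^2s/8$.

*Information available.* In a block of $t'\le t$ copies, reveal which copies lie in $\mathbb C^D$. This only refines the observation, because $\rho_P$ is block diagonal. The law of the revealed set does not depend on $P$. Its size is $m\sim\mathrm{Bin}(t',w)$, and those copies are in the state $(P/s)^{\otimes m}$. We have
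$$\mathbb Em^2\le t'w(1+tw),\qquad \mathbb Em^{3/2}\le\sqrt{\mathbb Em\,\mathbb Em^2}\le t'w\sqrt{1+tw}.$$
Also $\sqrt{1+tw}\le Cs$. By Lemma 10, the block has information at most $C(D/s)\,t'\varepsilon\sqrt{1+\varepsilon t}$.

Summing over the blocks of an $n$-copy protocol gives
$$\frac{D^2s}8\le C\,\frac Ds\,n\varepsilon\sqrt{1+\varepsilon t}.$$
Therefore $n\ge c\,dr^2/(\varepsilon\sqrt{1+\varepsilon t})$. In the present case $\kappa\le2r/\sqrt{1+\varepsilon t}$, so this is the claim. ∎

### Limited adaptivity

To see a weak component of a state, a measurement must nearly avoid the stronger components. The next inequality shows that nearly avoiding a random subspace requires information about it.

**Lemma 11 (a Hardy inequality).** Let $s\ge2$. Suppose an observation $x$ with information $\mathcal I$ determines unit vectors $v$ and weights $\nu_v\ge0$ such that $\sum_v\nu_v\,vv^*\preceq nI$. Then
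$$\mathbb E\sum_v\frac{\nu_v}{v^*Pv}\le4n\Big(\frac{D^2}s+\frac{\mathcal I}{s^2}\Big).$$

*Proof.* Fix $x$ and $v$. Write $q=q(x\mid P)$ and $h=v^*Pv$. By (6), $\|\nabla h\|_F^2=2h(1-h)$ and $\Delta h=2(s-Dh)$. For $\eta>0$, it follows that
$$\operatorname{div}\frac{\nabla h}{h+\eta}=\frac{2(s-Dh)}{h+\eta}-\frac{2h(1-h)}{(h+\eta)^2}\ge\frac{2(s-1)}{h+\eta}-2D .$$
Multiply by $q$ and integrate by parts over $P$:
$$2(s-1)\int\frac q{h+\eta}\le2D\int q+\int q\,\frac{|v^*Sv|}{h+\eta}.$$
Because $S=PSQ+QSP$, we have $v^*Sv=2\operatorname{Re}\big((Pv)^*Sv\big)$. Therefore
$$\frac{|v^*Sv|}{h+\eta}\le\frac{2\|Sv\|}{\sqrt{h+\eta}}\le\frac{s-1}{h+\eta}+\frac{\|Sv\|^2}{s-1}.$$
Absorb the first term on the left, let $\eta\downarrow0$, and use $s-1\ge s/2$. This yields
$$\int\frac qh\le\int q\,\Big(\frac{4D}s+\frac{4\|Sv\|^2}{s^2}\Big).$$
Finally, $\sum_v\nu_v\le nD$ and $\sum_v\nu_v\|Sv\|^2\le n\|S\|_F^2$. Sum over $v$ with weights $\nu_v$, and then over $x$. ∎

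**Proof of the lower bound in Theorem 2.** Put $\zeta=(200(k+1)\varepsilon)^{e(k)}$. If $\zeta>1$, then $\varepsilon^{-e(k)}\le\varepsilon^{-2}\le400k/\varepsilon$, and Theorem 1 gives the claim. So assume $\zeta\le1$.

Let $D=d$ and $s=\lfloor d/(100k)\rfloor$. Then $s\ge2$ and $s\ge d/(200k)$. Draw independent Haar rank-$s$ projectors $P_0,\dots,P_k$, and set
$$\rho=\sum_{j=0}^k\frac{w_j}sP_j,\qquad w_j=\frac{\zeta^{1-2^{-j}}}Z,\qquad Z=\sum_{j=0}^k\zeta^{1-2^{-j}}\in[1,k+1].$$
The weights satisfy
$$w_j^2/w_{j-1}\le\zeta,\qquad w_k\ge200\varepsilon .$$

Suppose that a successful $k$-round protocol uses at most $n\le s^3/(20\zeta)$ copies. Refine its measurements so that all elements have the form $\nu_v\,vv^*$ with $\|v\|=1$. Let $T_j$ consist of the internal randomness and the outcomes of rounds $1,\dots,j$. Let $\mathcal I_j$ be the information of $T_j$ about $P_j$ with the other projectors held fixed, averaged over all the projectors.

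*Claim: $\mathcal I_j<d^2s/8$ for all $j\le k$.*

Clearly $\mathcal I_0=0$. Let $j\ge1$. By (6), $\|\nabla(v^*P_jv)\|_F^2\le1/2$. Also $v^*\rho v\ge(w_{j-1}/s)\,v^*P_{j-1}v$. So the information of one measurement about $P_j$ is at most
$$\sum_v\nu_v\frac{(w_j/s)^2}{2\,v^*\rho v}\le\frac\zeta{2s}\sum_v\frac{\nu_v}{v^*P_{j-1}v}.$$

All measurements of rounds $1,\dots,j$ are determined by $T_{j-1}$. This is where the round structure is used. Their elements sum to at most $nI$. Apply Lemma 11 with $x=T_{j-1}$ and $P=P_{j-1}$, conditionally on the other projectors, and then average. By induction,
$$\mathcal I_j\le\frac{2\zeta n}s\Big(\frac{d^2}s+\frac{\mathcal I_{j-1}}{s^2}\Big)\le\frac{9\,\zeta n\,d^2}{4s^2}\le\frac9{80}\,d^2s<\frac{d^2s}8 .$$
This proves the claim.

*Success forces $\mathcal I_k\ge d^2s/8$.* Reveal $P_0,\dots,P_{k-1}$ after the protocol ends. The observation $(T_k,P_0,\dots,P_{k-1})$ has information $\mathcal I_k$ about $P_k$.

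Let $V$ project onto the orthogonal complement of the ranges of $P_0,\dots,P_{k-1}$. Then $V\rho V=(w_k/s)VP_kV$. By independence,
$$\mathbb E\operatorname{tr}((I-V)P_k)\le ks^2/d\le s/100 .$$
Let $R=(s/w_k)V\hat\rho V$, and let $Y$ be a rank-$s$ projector nearest to $R$. On success, (B1) and (B2) give $d_B(R,VP_kV)^2\le s/100$. By (B1), the triangle inequality and (7), we then have
$$s-\operatorname{tr}YP_k\le0.08s+8\operatorname{tr}((I-V)P_k).$$
Hence $\mathbb E\operatorname{tr}YP_k\ge\frac23\cdot0.92s-0.08s>s/2$. Lemma 9 gives $\mathcal I_k\ge d^2s/8$, contradicting the claim.

Therefore
$$n>\frac{s^3}{20\zeta}\ge c\,k^{-5}d^3\varepsilon^{-e(k)},$$
where the last step uses $e(k)\le2$. ∎
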